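\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Beurling's condition and Kozlov's problem]{Beurling's condition and Kozlov's problem for periodic dilation systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Beurling proved in 1945 that if the dilates $f(nx)$ of an odd $2$-periodic function are complete in $L^2(0,1)$, then the Bohr transform of $f$ has no zeros in Hilbert's multidisk. We prove the converse under a smoothness assumption that is best possible. It covers all H\"older functions, all functions of bounded variation, and all functions with $L^2$-modulus of continuity $O(\exp(-c\sqrt{\log(1/\delta)}))$. For discontinuous functions of bounded variation we turn the criterion into an explicit arithmetic description of the jumps. As an application, we settle Kozlov's problem for all real parameters: the dilates of the indicator function of $(0,r)$ are complete exactly when $r=\frac12$, $\frac23$ or $1$.
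\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Let $f\in L^2(0,1)$, and extend $f$ to an odd $2$-periodic function on $\R$. Call $f$ a \emph{generator} if the dilation system $\{f(nx):n\ge1\}$ is complete in $L^2(0,1)$. The problem of describing the generators was raised by Wintner \cite{Win} and Beurling \cite{Beu}.

Write $f=\sum_{n\ge1}a_ns_n$, where $s_n(x)=\sqrt2\sin n\pi x$. For a sequence $\zeta=(\zeta_2,\zeta_3,\zeta_5,\dots)$ indexed by the primes and for $n=\prod p^{\alpha_p}$, put $\zeta^{[n]}=\prod\zeta_p^{\alpha_p}$. The \emph{Bohr transform}
$$Bf(\zeta)=\sum_{n=1}^\infty a_n\zeta^{[n]}$$
converges absolutely on Hilbert's multidisk $\D_2^\infty=\D^\infty\cap\ell^2$. Beurling showed that every generator satisfies
\begin{equation}\label{B}
Bf(\lambda)\ne0\quad\text{for all }\lambda\in\D_2^\infty .
\end{equation}
We call \eqref{B} \emph{Beurling's condition}. It is not sufficient in general, since $Bf$ may be a singular inner function of $\zeta_2$. In that example, however, $f$ is a very rough lacunary series. One is led to ask how much regularity of $f$ makes \eqref{B} sufficient.

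Neuwirth, Ginsberg and Newman \cite{NGN} proved sufficiency for trigonometric polynomials. Nikolski \cite{Ni1} extended this to the case in which $Bf$ depends on finitely many variables and is holomorphic near the closed polydisk. Following Hedenmalm, Lindqvist and Seip \cite{HLS}, he also obtained sufficient conditions involving the integrability of $1/Bf$. Dan and Guo \cite{DG2} treated Bohr transforms with a product structure. The recent survey \cite{Ni2} and its sequel \cite{AN} study the problem in Banach sequence lattices, where Beurling's condition is shown to suffice for products of so-called free polynomials. To our knowledge, when there is no restriction on the primes occurring in the spectrum of $f$, sufficiency was not known even for Lipschitz functions.

The best known test case is due to Kozlov \cite{Ko}: for which $r\in(0,1]$ is $\mathbf 1_{(0,r)}$ a generator? He announced that it is for $r=\frac12,\frac23,1$, and that it is not for $r$ near $\frac13$; see also \cite{Ni1}. Dan and Guo \cite{DG3} analyzed step functions with rational jumps by means of Dirichlet characters, and showed that these three values are the only rational solutions. Irrational jumps lie outside the scope of that classification.

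A related setting appears in an earlier paper of Dan and Guo \cite{DG1}, on doubly commuting sequences of contractions. They apply a disk automorphism $\varphi_{\lambda_p}$ to each operator of the sequence and study the resulting defect operators for all $\lambda$ at once. In infinitely many variables the defect spaces fall into mutually orthogonal classes. A class depends only on the tail of $\lambda$, so that any finite set of coordinates remains free, and there may be a further part which no defect space detects \cite[Theorems 1.3 and 1.5]{DG1}. The prime dilations form such a sequence, and \eqref{B} says that none of its nonzero defect operators annihilates $f$.

In this paper we determine for which smoothness classes this test decides completeness. We then use a splitting of $\lambda$ into a free head and a remote tail to carry out the test for functions with jumps.

\subsection{Statements of the main results}
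Let $\Omega(n)$ be the number of prime factors of $n$, counted with multiplicity. For $m\ge1$ put
$$M_m(f)=\Big(\sum_{n=1}^\infty\Omega(n)^{2m}|a_n|^2\Big)^{1/2}.$$

\begin{defn}
A function $f\in L^2(0,1)$ is of \emph{Stieltjes type} if all $M_m(f)$ are finite and $\sum_{m\ge1}M_m(f)^{-1/(2m)}=\infty$, where $1/0=\infty$.
\end{defn}

Equivalently, $f$ is a Stieltjes vector, in the sense of Nussbaum \cite{Nu}, for the operator $s_n\mapsto\Omega(n)s_n$. Since $\Omega(n)\le\log_2n$, this is a very weak smoothness requirement. Let $\D_0^\infty$ be the set of finitely supported points of $\D^\infty$.

\begin{thm}\label{main}
Let $f$ be of Stieltjes type. The following are equivalent:
\begin{itemize}
\item[(1)] $f$ is a generator;
\item[(2)] $Bf$ has no zeros in $\D_2^\infty$;
\item[(3)] $Bf$ has no zeros in $\D_0^\infty$.
\end{itemize}
\end{thm}

The divergence condition cannot be weakened.

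\begin{thm}\label{sharp}
Let $W_m>0$ $(m\ge1)$, with $W_m^{1/m}$ nondecreasing and $\sum_mW_m^{-1/(2m)}<\infty$. Then there are $f=\sum_{k\ge0}c_ks_{2^k}$ and $C>0$ such that $M_m(f)\le C^mW_m$ for all $m$, $f$ satisfies \eqref{B}, and $f$ is not a generator.
\end{thm}

Theorem \ref{sharp} is a one-variable phenomenon, and the threshold is the classical one for quasianalyticity in the disk \cite{Ca,Kor}. The point of Theorem \ref{main} is that infinitely many primes create no further obstruction. To express this in familiar terms, put
$$\omega_2(f,\delta)=\sup_{|t|\le\delta}\|f(\cdot+t)-f\|_{L^2(-1,1)}.$$

\begin{cor}\label{modulus}
\textup{(1)} Suppose that $\omega_2(f,\delta)=O(\exp(-c\sqrt{\log(1/\delta)}))$ as $\delta\to0$, for some $c>0$. Then $f$ is a generator if and only if it satisfies \eqref{B}. This applies if $f$ is H\"older continuous on $[0,1]$, if $f$ has bounded variation, or if $\sum n^\varepsilon|a_n|^2<\infty$ for some $\varepsilon>0$.

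\textup{(2)} For each $0<\beta<\frac12$ there is an $f$ with uniform modulus of continuity $O(\exp(-(\log(1/\delta))^\beta))$ which satisfies \eqref{B} and is not a generator.
\end{cor}

We also obtain the exact meaning of Beurling's condition when no smoothness is assumed.

\begin{cor}\label{closure}
A nonzero $f\in L^2(0,1)$ satisfies \eqref{B} if and only if it is a limit of generators. In that case $\sum a_nn^{-\varepsilon}s_n$ is a generator for every $\varepsilon>0$.
\end{cor}

Now let $f$ have bounded variation. Let $\nu_f$ be the measure on $\R/\Z$ which is the derivative of $\theta\mapsto f(2\theta)$, and let
$$J_f(\theta)=\nu_f(\{\theta\})=f(2\theta+)-f(2\theta-).$$
Jumps of the odd periodic extension at the integers are included. Below, $\mu$ is the M\"obius function, and the constant $1$ counts as the primitive Dirichlet character of conductor $1$.

\begin{thm}\label{jumps}
Let $f$ have bounded variation, with $J_f\not\equiv0$. Then $f$ is a generator if and only if there is a primitive Dirichlet character $\psi$, of conductor $q$, such that the following hold:
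\begin{itemize}
\item[(1)] $\nu_f$ is the sum of a multiple of Lebesgue measure and a measure carried by $\Q/\Z$;
\item[(2)] for every reduced fraction $a/l$, we have $J_f(a/l)=\overline{\psi(a)}J_f(1/l)$ if $q\mid l$, and $J_f(a/l)=0$ otherwise;
\item[(3)] the absolutely convergent series
$$P_f(\zeta)=\sum_{k=1}^\infty J_f\Big(\frac1{qk}\Big)\sum_{d\mid k}\mu(k/d)\,\overline{\psi(k/d)}\,\zeta^{[d]}$$
has no zeros in $\D_0^\infty$.
\end{itemize}
\end{thm}

If $f$ has finitely many jumps, then $P_f$ is a polynomial. For step functions with rational jumps, a criterion of this form is due to Dan and Guo \cite{DG3}. Theorem \ref{jumps} shows in particular that a single irrational jump destroys completeness.

\begin{cor}\label{kozlov}
\textup{(1)} For real $r\in(0,1]$, the function $\mathbf 1_{(0,r)}$ is a generator if and only if $r\in\{\frac12,\frac23,1\}$.

\textup{(2)} Let $f$ be continuous and of bounded variation on $[0,1]$, with $(f(0),f(1))\ne(0,0)$. Then $f$ is a generator if and only if $f$ is affine and $|f(0)+f(1)|\ge|f(1)|$.
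\end{cor}

We do not describe the generators among arbitrary $L^2$ functions. That problem contains the description of all cyclic vectors of $H^2(\D^2)$, for which no useful criterion is known \cite[Section 1.4]{Ni2}.

Theorem \ref{main} is proved in Section 3. Theorem \ref{sharp} and Corollaries \ref{modulus} and \ref{closure} are proved in Section 4, and the results on jumps in Section 5. Remark \ref{sectors} notes a resemblance to \cite{DG1}; the proofs do not depend on its theorems.

\section{Some preparations}

This section sets up the function model, records two facts about homogeneous components, and gives two lemmas in one variable.

\subsection{The dilation sequence and its defect operators}
The operators $V_pf(x)=f(px)$, with $p$ prime, form a doubly commuting sequence of pure isometries. The Bohr transform is a unitary map onto the Hardy space $H^2=H^2(\D_2^\infty)$, which has the orthonormal basis $\{\zeta^{[n]}\}$, and it turns $V_p$ into multiplication by $\zeta_p$.

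For $F\in H^2$, let $[F]$ be the closed span of $\{\zeta^{[n]}F:n\ge1\}$. Thus $f$ is a generator if and only if $Bf$ is \emph{cyclic}, meaning that $[Bf]=H^2$, or equivalently that $1\in[Bf]$. The reproducing kernel $\mathbf K_\lambda$ at $\lambda\in\D_2^\infty$ has norm $\prod_p(1-|\lambda_p|^2)^{-1/2}$. These facts may be found in \cite{HLS,Ni1}.

With $\varphi_a(z)=(a-z)/(1-\bar az)$, the defect operators of \cite{DG1} are
$$D_\lambda=\prod_p\big(I-\varphi_{\lambda_p}(V_p)\varphi_{\lambda_p}(V_p)^*\big),\qquad\lambda\in\D^\infty .$$
If $\lambda\in\D_2^\infty$, then $D_\lambda$ is the projection onto $\C B^{-1}\mathbf K_\lambda$; otherwise $D_\lambda=0$ \cite[Section 2]{DG1}. Hence \eqref{B} says that $D_\lambda f\ne0$ whenever $D_\lambda\ne0$.

Let $\D^{(d)}$ be the polydisk of points supported on the primes $p\le d$. Let $E_d$ be the orthogonal projection on $H^2$ which sets $\zeta_p=0$ for all $p>d$. We call $F\in H^2$ \emph{zero-free} if it has no zeros in $\D_2^\infty$.

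\begin{lem}\label{hurwitz}
Let $F\in H^2$.
\begin{itemize}
\item[(1)] If $F$ is cyclic, then $F$ is zero-free.
\item[(2)] If $F$ has no zeros in $\D_0^\infty$, then $F$ is zero-free.
\item[(3)] Suppose that $G_j\to F$ in $H^2$ and that, for each $d$, the functions $G_j$ have no zeros in $\D^{(d)}$ for large $j$. Then $F$ is zero-free or $F=0$.
\end{itemize}
\end{lem}

\begin{proof}
(1) If $F(\lambda)=0$, then $\mathbf K_\lambda\perp[F]$.

(2) Let $0\ne\lambda\in\D_2^\infty$. On the disk $|z|<1/\sup_p|\lambda_p|$, which contains $1$, the functions $(E_dF)(z\lambda)$ have no zeros and converge locally uniformly to $F(z\lambda)$. Since $F(0)\ne0$, Hurwitz's theorem gives $F(\lambda)\ne0$.

(3) The convergence is locally uniform on each $\D^{(d)}$. If $F$ has a zero in $\D_0^\infty$, then by Hurwitz's theorem it vanishes identically on $\D^{(d)}$ for all large $d$, so $F=0$. Otherwise (2) applies.
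\end{proof}

\subsection{Homogeneous components}
We regard $H^2$ as a subspace of $L^2(\T^\infty)$, with normalized Haar measure, and take products almost everywhere. Let $\mathcal H_k$ be the closed span of the monomials $\zeta^{[n]}$ with $\Omega(n)=k$. Write $F=\sum_{k\ge0}F_k$ with $F_k\in\mathcal H_k$.

Call $F$ \emph{smooth} if $\|F_k\|=O(k^{-N})$ for every $N$. For smooth $F$ put $\cN^mF=\sum_kk^mF_k$. Note that $M_m(f)=\|\cN^mBf\|$. Let $\mathcal A$ be the algebraic sum of the spaces $\mathcal H_k$.

\begin{lem}\label{product}
\textup{(1)} If $P\in\mathcal H_k$ and $U\in\mathcal H_d$, then $PU\in\mathcal H_{k+d}$ and
$$\|PU\|^2\le\binom{k+d}{d}\|P\|^2\|U\|^2.$$
In particular, $\mathcal A$ is an algebra and $\|P\|_{L^4}\le2^{k/2}\|P\|$.

\textup{(2)} If $F$ is smooth and $U\in\mathcal A$, then $FU\in[F]$.
\end{lem}

\begin{proof}
(1) An integer with $k+d$ prime factors has at most $\binom{k+d}d$ divisors with $d$ prime factors. For polynomials, the inequality follows by applying the Cauchy--Schwarz inequality to each coefficient of $PU$. In general, the polynomials $(E_jP)(E_jU)$ then form a Cauchy sequence in $\mathcal H_{k+d}$, and they converge to $PU$ in $L^1$. For the $L^4$ estimate, take $U=P$ and use $\binom{2k}k\le4^k$.

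(2) We may assume that $U\in\mathcal H_d$. Since $\binom{k+d}d\le(k+1)^d$, part (1) gives
$$\|FU\|^2\le\|U\|^2\sum_k(k+1)^d\|F_k\|^2 .$$
Applying this to $U-E_jU$, we see that the polynomial multiples $F\cdot E_jU$ of $F$ converge to $FU$.
\end{proof}

\begin{lem}\label{majorant}
Let $F$ be smooth, with $F_0=1$. For $N\ge0$ and $w\in\T^\infty$ put
$$A_N(w)=\sum_{k\ge0}(1+k)^N|F_k(w)|,\qquad L(w)=1+\log A_0(w).$$
Then $L\ge1$, and $A_NL^m\in L^2(\T^\infty)$ for all $N,m\ge0$.
\end{lem}

\begin{proof}
We have $A_0\ge|F_0|=1$, and $A_N\in L^2$ by the triangle inequality. So we may assume that $m\ge1$. Since $e^L\in L^2$,
$$\int_{\{L>2k\}}L^{4m}\le e^{-2k}\int L^{4m}e^L\le C^4e^{-2k},$$
with $C$ independent of $k$. By H\"older's inequality and Lemma \ref{product},
$$\|F_kL^m\|_{L^2}\le(2k)^m\|F_k\|+Ce^{-k/2}\|F_k\|_{L^4}\le\big((2k)^m+C\big)\|F_k\|.$$
Multiply by $(1+k)^N$ and sum over $k$.
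\end{proof}

\subsection{Two lemmas in one variable}
The argument of \cite{NGN} rests on the inequality $|u(1)|\le2^{\deg u}|u(r)|$ for polynomials without zeros in $\D$. We need a substitute for smooth functions.

\begin{lem}\label{ngn}
Let $N\ge1$. Let $u$ be holomorphic and without zeros in $\D$, continuous on $\overline\D$, and such that $|u^{(N)}|\le A$ in $\D$. Then
$$|u(1)|\le8^N|u(r)|+2^{N+1}A(1-r)^N,\qquad0\le r<1.$$
\end{lem}

\begin{proof}
Put $\delta=1-r$ and $S=\sup_{|z|<1}|u(r+\delta z)|$, so that $|u(1)|\le S$. We may assume that $S>2^{N+1}A\delta^N$. The function $g(z)=u(r+\delta z)/S$ has no zeros in $\D$, and $\sup_\D|g|=1$. Its Taylor polynomial $P$ of degree at most $N-1$ satisfies $|g-P|\le\eta:=2^{-N-1}$ in $\D$. By the maximum principle applied to $z^{N-1}P(1/z)$,
$$\max_{|z|=1/2}|P|\ge2^{1-N}\max_{|z|=1}|P|\ge2^{1-N}(1-\eta).$$
Hence there is a point $z_0$ with $|z_0|=\frac12$ and $|g(z_0)|\ge2^{1-N}-2\eta=2^{-N}$. Harnack's inequality for the nonnegative harmonic function $-\log|g|$ gives $|g(0)|\ge|g(z_0)|^3\ge8^{-N}$. That is, $S\le8^N|u(r)|$.
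\end{proof}

We also use Carleman's criterion for the Stieltjes moment problem \cite{ST}: a finite positive measure on $[0,\infty)$ whose moments $\rho_m$ are finite and satisfy $\sum_{m\ge1}\rho_m^{-1/(2m)}=\infty$ is the only positive measure on $[0,\infty)$ with these moments.

\begin{lem}\label{carleman}
Let $c_0,c_1,\ldots$ be complex numbers such that $\rho_m=\sum_kk^m|c_k|$ is finite for all $m$ and $\sum_{m\ge1}\rho_m^{-1/(2m)}=\infty$. If $\sum_kk^mc_k=0$ for all $m\ge0$, where $0^0=1$, then all $c_k$ vanish.
\end{lem}

\begin{proof}
The two measures $\sum_k(\re c_k)^\pm\delta_k$ have the same moments, which are at most $\rho_m$. By Carleman's criterion they are equal, so $\re c_k=0$. The imaginary parts are treated in the same way.
\end{proof}

\section{Sufficiency of Beurling's condition}

The classical way to prove cyclicity is to multiply $F$ by $1/F(r\,\cdot)$. In infinitely many variables this reciprocal need not be bounded. We use logarithmic derivatives instead. They grow only polynomially as $r\to1$, so the error term in Lemma \ref{ngn} can absorb them.

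\begin{prop}\label{derivative}
If $F\in H^2$ is smooth and zero-free, then $\cN^mF\in[F]$ for every $m\ge0$.
\end{prop}

In one variable this reflects Caughran's theorem \cite{Cau} that the singular inner factor of a sufficiently smooth function divides its derivative.

\begin{proof}
Normalize so that $F_0=F(0)=1$, and let $A_N$ and $L$ be as in Lemma \ref{majorant}. It suffices to prove that
\begin{equation}\label{falling}
\sum_kk(k-1)\cdots(k-m+1)F_k\in[F]
\end{equation}
for each $m\ge1$. Fix $m$. We divide the proof into three steps.

\medskip
\noindent\textit{Step I. The slices of $F$ and their logarithms.}
\medskip

For almost every $w\in\T^\infty$, all $A_N(w)$ are finite. For such $w$ put
$$u_w(z)=\sum_{k\ge0}F_k(w)z^k .$$
All derivatives of $u_w$ are continuous on $\overline\D$, and $|u_w^{(N)}|\le A_N(w)$. Moreover $u_w(0)=1$, and $u_w(1)=F(w)$ almost everywhere.

Since $E_dF\to F$, along a subsequence we have
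$$\sum_k|F_k(w)-E_dF_k(w)|^2\to0\quad\text{for almost every }w.$$
The function $z\mapsto\sum_kE_dF_k(w)z^k$ is the restriction of $F$ to a disk in $\D^{(d)}$, so it has no zeros in $\D$. By Hurwitz's theorem, $u_w$ has no zeros in $\D$ for almost every $w$.

For each fixed $t\in\T$ we have $u_w(t)=F(tw)$ for almost every $w$. So the set $\{w:u_w(t)=0\}$ has the same measure as $\{F=0\}$. On the other hand, $u_w$ is a nonzero function of the disk algebra, so $u_w(t)\ne0$ for almost every $t$. By Fubini's theorem,
\begin{equation}\label{nonzero}
F(w)\ne0\quad\text{for almost every }w\in\T^\infty .
\end{equation}

Write
$$h_w(z)=\log u_w(z)=\sum_{k\ge1}H_k(w)z^k .$$
Each $H_k$ is a fixed polynomial in $F_1,\dots,F_k$, and hence belongs to $\mathcal A$. Since $h_w(0)=0$ and $\re h_w\le L(w)$, Carath\'eodory's inequality gives $|H_k(w)|\le2L(w)$. Therefore, for $j\ge1$ and $0\le r<1$,
\begin{equation}\label{logder}
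|h_w^{(j)}(r)|\le2\,j!\,L(w)(1-r)^{-j-1}\le2\,j!\,L(w)(1-r)^{-2j}.
\end{equation}
The same bound holds for every partial sum of the Taylor series of $h_w$.

\medskip
\noindent\textit{Step II. For $0\le r<1$, the function $U_r(w)=u_w^{(m)}(r)/u_w(r)$ satisfies $FU_r\in[F]$.}
\medskip

Repeated differentiation of $u_w=e^{h_w}$ gives
$$U_r(w)=Y_m\big(h_w'(r),\dots,h_w^{(m)}(r)\big),$$
where $Y_m$ is a fixed linear combination of monomials $x_{j_1}\cdots x_{j_s}$ with $j_1+\dots+j_s=m$. By \eqref{logder},
\begin{equation}\label{Ubound}
|U_r|\le C_mL^m(1-r)^{-2m}.
\end{equation}
Let $U_{r,K}$ be defined by the same formula, with $h_w$ replaced by its $K$-th partial sum. Then $U_{r,K}\in\mathcal A$, so $FU_{r,K}\in[F]$ by Lemma \ref{product}. The functions $U_{r,K}$ also satisfy \eqref{Ubound}, and they converge to $U_r$ almost everywhere as $K\to\infty$. Since $|F|L^m\le A_0L^m\in L^2$, dominated convergence gives $FU_r\in[F]$.

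\medskip
\noindent\textit{Step III. The limit $r\to1$.}
\medskip

Apply Lemma \ref{ngn} to $u_w$ with $N=2m$, and multiply by $|U_r(w)|$. Using \eqref{Ubound}, we obtain
\begin{align*}
|F(w)U_r(w)|&\le8^{2m}|u_w^{(m)}(r)|+2^{2m+1}A_{2m}(w)(1-r)^{2m}|U_r(w)|\\
&\le\big(8^{2m}+2^{2m+1}C_m\big)A_{2m}(w)L(w)^m .
\end{align*}
The last expression is independent of $r$, and it belongs to $L^2$ by Lemma \ref{majorant}. By \eqref{nonzero}, for almost every $w$,
$$F(w)U_r(w)=\frac{u_w(1)}{u_w(r)}\,u_w^{(m)}(r)\longrightarrow u_w^{(m)}(1)\qquad(r\to1).$$
So the convergence holds in $L^2$ as well. The function $w\mapsto u_w^{(m)}(1)$ is the sum in \eqref{falling}, and Step II shows that it lies in $[F]$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{main}.}
Lemma \ref{hurwitz} gives (1)$\Rightarrow$(2)$\Leftrightarrow$(3). Assume (2) and put $F=Bf$. Since $\|F_k\|\le k^{-m}M_m(f)$ for $k,m\ge1$, the function $F$ is smooth. Let $G\in H^2\ominus[F]$, and put $c_k=\langle F_k,G_k\rangle$. By Proposition \ref{derivative},
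$$\sum_kk^mc_k=\langle\cN^mF,G\rangle=0,\qquad m\ge0.$$
By the Cauchy--Schwarz inequality, $\sum_kk^m|c_k|\le M_m(f)\|G\|$ for $m\ge1$. As $f$ is of Stieltjes type, Lemma \ref{carleman} applies and gives $c_0=F(0)\overline{G(0)}=0$. Since $F(0)\ne0$, we get $G\perp1$. Thus $1\in[F]$, and $f$ is a generator. \qed

\begin{rem}
For $f$ of Stieltjes type, the same criterion holds in $L^s(0,1)$ for $1\le s\le2$. Indeed, completeness in $L^2$ implies completeness in $L^s$. Conversely, if $Bf(\lambda)=0$ for some $\lambda\in\D_0^\infty$, then the nonzero bounded function $\sum_n\overline{\lambda^{[n]}}s_n$ is orthogonal to every dilate of $f$.
\end{rem}

\section{The smoothness threshold}

We first show that Theorem \ref{main} is sharp. The example uses the infinite product familiar from the Denjoy--Carleman theorem.

\medskip
\noindent\textbf{Proof of Theorem \ref{sharp}.}
Put $\varepsilon_j=W_j^{-1/(2j)}$ and $\kappa=1+2\sum_j\varepsilon_j$. The sequence $(\varepsilon_j)$ is nonincreasing, so $m\varepsilon_m\le\kappa$ and
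\begin{equation}\label{W}
(\varepsilon_1\cdots\varepsilon_m)^{-2}\le W_m,\qquad m^{2m}\le\kappa^{2m}W_m .
\end{equation}
The entire function
$$\Psi(w)=e^{-w}\prod_{j=1}^\infty\Big(\frac{1-e^{-\varepsilon_jw}}{\varepsilon_jw}\Big)^2$$
has no zeros in $\re w>0$. If $\re w\ge-X$ with $X\ge0$, then
$$\Big|\frac{1-e^{-\varepsilon_jw}}{\varepsilon_jw}\Big|=\Big|\int_0^1e^{-\varepsilon_jwt}\,dt\Big|\le e^{\varepsilon_jX}\min\Big\{1,\frac2{\varepsilon_j|w|}\Big\}.$$
By \eqref{W}, for every $m\ge1$,
\begin{equation}\label{Psi}
|\Psi(w)|\le e^{\kappa X}\min\big\{1,(2/|w|)^{2m}W_m\big\},\qquad\re w\ge-X.
\end{equation}

Let $u(z)=\Psi(1/(1-z))=\sum_kc_kz^k$ and $f=\sum_kc_ks_{2^k}$, so that $Bf(\zeta)=u(\zeta_2)$. Since $\re(1/(1-z))>\frac12$ in $\D$, we have $0<|u|\le1$ there. So $f\in L^2$, and $f$ satisfies \eqref{B}. Moreover, $u$ is the product of a bounded holomorphic function and the inner function
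$$I(z)=\exp\Big(-\frac12\cdot\frac{1+z}{1-z}\Big).$$
Hence $[Bf]\subseteq I(\zeta_2)H^2$. Every $G$ in the latter space satisfies $|G(0)|\le e^{-1/2}\|G\|$, so $1\notin[Bf]$ and $f$ is not a generator.

It remains to estimate $M_m(f)$. Let $z\in\D$ and $d=|1-z|$. For $z'\ne1$ write $w'=1/(1-z')$.

Suppose first that $d\le1/(2m)$. On the disk $|z'-z|\le md^2$ we have $d/2\le|1-z'|\le3d/2$ and $|w'-1/(1-z)|\le2m$. Thus $\re w'\ge-2m$ and $2/|w'|\le3d$. Cauchy's estimate and \eqref{Psi} give
$$|u^{(m)}(z)|\le m!\,(md^2)^{-m}e^{2\kappa m}(3d)^{2m}W_m\le(9e^{2\kappa})^mW_m .$$

Suppose next that $d>1/(2m)$. On the disk $|z'-z|\le1/(4m)$ we have $|w'|\le4m$. By \eqref{Psi} and \eqref{W},
$$|u^{(m)}(z)|\le m!\,(4m)^me^{4\kappa m}\le(4\kappa^2e^{4\kappa})^mW_m .$$

Finally, $k^m\le e^mk(k-1)\cdots(k-m+1)$ for $k\ge m$, and $\sum|c_k|^2\le1$. Consequently
$$M_m(f)=\Big(\sum_kk^{2m}|c_k|^2\Big)^{1/2}\le m^m+e^m\sup_\D|u^{(m)}|\le C^mW_m ,$$
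where \eqref{W} was used once more. \qed

\medskip
\noindent\textbf{Proof of Corollary \ref{modulus}.}
(1) By Parseval's identity,
\begin{equation}\label{parseval}
\|f(\cdot+t)-f\|^2_{L^2(-1,1)}=4\sum_n|a_n|^2(1-\cos n\pi t).
\end{equation}
Averaging over $0<t<1/K$ gives $\sum_{n\ge K}|a_n|^2\le\omega_2(f,1/K)^2$. Since $\Omega(n)=k$ implies $n\ge2^k$, the function $F=Bf$ satisfies
$$\|F_k\|\le\omega_2(f,2^{-k})\le Ce^{-b\sqrt k}$$
for some $b>0$. Therefore
$$M_m(f)^2\le C^2\Big(\sum_ke^{-b\sqrt k}\Big)\sup_{k}k^{2m}e^{-b\sqrt k}\le C'(4m/b)^{4m}.$$
So $M_m(f)^{1/(2m)}=O(m)$, and Theorem \ref{main} applies.

In each of the three listed cases, $\omega_2(f,\delta)=O(\delta^\eta)$ for some $\eta>0$. When $\sum n^\varepsilon|a_n|^2<\infty$ this follows from \eqref{parseval}. That case includes functions of bounded variation, for which $a_n=O(1/n)$. A H\"older function on $[0,1]$ is the sum of an affine function and a function whose odd periodic extension is H\"older.

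(2) Choose $\gamma$ with $\beta<\gamma<\frac12$, and apply Theorem \ref{sharp} with $W_m=m^{m/\gamma}$. Then $|c_k|\le(Cm^{1/\gamma}/k)^m$ for all $k,m\ge1$. For large $k$, take $m=\lfloor(k/(eC))^\gamma\rfloor$. This gives $c_k=O(e^{-bk^\gamma})$ with $b>0$. Now
$$|f(x+t)-f(x)|\le\sqrt2\sum_k|c_k|\min\{2,\pi2^k|t|\}.$$
Splitting the sum at $2^k=|t|^{-1/2}$, we bound it by
$$O(|t|^{1/2})+O\big(\exp(-b'(\log(1/|t|))^\gamma)\big)$$
with $b'>0$. Since $\gamma>\beta$, the assertion follows. \qed

\medskip
\noindent\textbf{Proof of Corollary \ref{closure}.}
A nonzero limit of generators satisfies \eqref{B} by Lemma \ref{hurwitz}. Conversely, let $f$ satisfy \eqref{B}, and put $f_\varepsilon=\sum a_nn^{-\varepsilon}s_n$. Then $Bf_\varepsilon(\lambda)=Bf((p^{-\varepsilon}\lambda_p)_p)\ne0$ on $\D_2^\infty$. By Corollary \ref{modulus}, $f_\varepsilon$ is a generator, and $f_\varepsilon\to f$ as $\varepsilon\to0$. \qed

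\section{Functions with jumps and Kozlov's problem}

For functions of bounded variation, completeness has now been reduced to the absence of zeros. To look for zeros, we keep finitely many coordinates of $\lambda$ free and spread the remaining ones over a long block of very large primes.

Throughout this section, $e(x)=e^{2\pi ix}$ and $\phi$ is Euler's function. For $c=(c_n)_{n\ge1}\in\ell^\infty$ put
$$G_c(\zeta)=\sum_{n=1}^\infty\frac{c_n}n\zeta^{[n]}\in H^2,\qquad\cZ=\{c\in\ell^\infty:G_c\text{ is zero-free}\}\cup\{0\}.$$
Bounded coordinatewise convergence of $c$ implies convergence of $G_c$ in $H^2$. In particular, $\cZ$ is norm closed by Lemma \ref{hurwitz}.

For a finite complex measure $\sigma$ on $\R/\Z$, let $\widehat\sigma\in\ell^\infty$ be given by $\widehat\sigma_n=\int e(n\theta)\,d\sigma(\theta)$ for $n\ge1$. By dominated convergence,
\begin{equation}\label{atoms}
\sigma(\{\theta\})=\lim_{N\to\infty}\frac1N\sum_{n=1}^N\widehat\sigma_n\,e(-n\theta).
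\end{equation}
If $f$ has bounded variation, integration by parts gives
\begin{equation}\label{parts}
G_{\widehat{\nu_f}}=\sqrt2\,\pi\,Bf .
\end{equation}

\subsection{Operators coming from the tail}
For each $j\ge1$ choose $y_j$ so that the set $\mathcal P_j$ of primes in $(j,y_j]$ satisfies $\ell_j:=\sum_{p\in\mathcal P_j}1/p\ge j$. For a bounded function $g$ on the primes, put
$$\E_j[g(p)]=\frac1{\ell_j}\sum_{p\in\mathcal P_j}\frac{g(p)}p .$$
Fix a free ultrafilter $\mathcal U$ on the positive integers, and define a bounded operator $R_g$ on $\ell^\infty$ by
$$(R_gc)_n=\lim_{j\to\mathcal U}\E_j[g(p)c_{pn}].$$

\begin{prop}\label{flow}
For every bounded $g$ and every $t\in\C$, we have $e^{tR_g}\cZ\subseteq\cZ$.
\end{prop}

\begin{proof}
By rescaling $t$ we may assume that $|g|\le1$. Define commuting contractions $T_p$ on $\ell^\infty$ by $(T_pc)_n=c_{pn}$. Let $\varepsilon\in\C$ with $|\varepsilon|\le\frac12$. Define $\eta^{(j)}\in\D_0^\infty$ by $\eta_p^{(j)}=\varepsilon g(p)/\ell_j$ for $p\in\mathcal P_j$, and $\eta_p^{(j)}=0$ otherwise. Put
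$$S_{\varepsilon,j}=\prod_{p\in\mathcal P_j}\Big(I-\frac{\eta_p^{(j)}}pT_p\Big)^{-1}.$$
A point $\lambda\in\D^{(j)}$ and the point $\eta^{(j)}$ have disjoint supports. Expanding the product therefore gives
\begin{equation}\label{headtail}
G_{S_{\varepsilon,j}c}(\lambda)=G_c(\lambda+\eta^{(j)}),\qquad\lambda\in\D^{(j)}.
\end{equation}

Since $\sum_p|\eta_p^{(j)}|/p\le|\varepsilon|$, the terms of degree $k$ in the expansion of $S_{\varepsilon,j}$ have total norm at most $|\varepsilon|^k$. The term of degree one is $\varepsilon\,\E_j[g(p)T_p]$. Let $S_\varepsilon c$ be the coordinatewise limit of $S_{\varepsilon,j}c$ along $\mathcal U$. Then $S_\varepsilon$ is linear, and
\begin{equation}\label{firstorder}
\|S_\varepsilon-I-\varepsilon R_g\|\le2|\varepsilon|^2 .
\end{equation}

Let $0\ne c\in\cZ$. Since there are only countably many coordinates, some subsequence of $S_{\varepsilon,j}c$ converges boundedly and coordinatewise to $S_\varepsilon c$. By \eqref{headtail} and Lemma \ref{hurwitz}(3), $S_\varepsilon c\in\cZ$. Thus $S_\varepsilon\cZ\subseteq\cZ$.

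By \eqref{firstorder}, the operators $S_{t/N}$ and $e^{tR_g/N}$ differ by $O(N^{-2})$ in norm, and both have norm $1+O(N^{-1})$. Telescoping gives $S_{t/N}^N\to e^{tR_g}$ in norm. As $\cZ$ is closed, the proof is complete.
\end{proof}

\begin{cor}\label{rigid}
Let $c\in\cZ$ and $R=R_g$.
\begin{itemize}
\item[(1)] If $R^2c=0$, then $Rc=0$.
\item[(2)] If $R^2c=Rc$, then $Rc=0$ or $Rc=c$.
\end{itemize}
\end{cor}

\begin{proof}
Assume that $Rc\ne0$. Then $c\ne0$, and $e^{tR}c\ne0$ because $e^{tR}$ is invertible. By Proposition \ref{flow}, $G_{e^{tR}c}$ is zero-free for every $t\in\C$.

In case (1) this function is $G_c+tG_{Rc}$. At a point where $G_{Rc}\ne0$, it vanishes for a suitable $t$. This is a contradiction.

In case (2) it is $G_{c-Rc}+e^tG_{Rc}$. Suppose that $c\ne Rc$. For large $d$, neither $G_{c-Rc}$ nor $G_{Rc}$ vanishes identically on $\D^{(d)}$, so there is a point at which both are nonzero. Again a suitable $t$ produces a zero, which is a contradiction.
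\end{proof}

To compute $R_g$ we use two classical results \cite{IK}. The first is the equidistribution of the primes among the reduced residue classes of a fixed modulus. The second is Vinogradov's theorem that $\sum_{p\le y}e(px)=o(\pi(y))$ for every irrational $x$.

\begin{lem}\label{primes}
Let $\rho$ be a periodic function on $\Z$, and let $x\in\R/\Z$. If $x$ is irrational, then $\E_j[\rho(p)e(px)]\to0$. If $x$ is rational and $Q$ is a period of $n\mapsto\rho(n)e(nx)$, then
$$\E_j[\rho(p)e(px)]\longrightarrow\frac1{\phi(Q)}\sum_{v\in(\Z/Q\Z)^\times}\rho(v)e(vx).$$
\end{lem}

\begin{proof}
The function $\rho$ is a linear combination of exponentials with rational frequencies. So the two quoted results give these limits for the ordinary averages over $p\le y$. By partial summation, the same limits hold for the averages with weights $1/p$. The primes $p\le j$ have total weight $o(\ell_j)$ and may be discarded.
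\end{proof}

These are ordinary limits, so dominated convergence may be applied to them. We begin with irrational atoms.

\begin{lem}\label{irrational}
If $\widehat\sigma\in\cZ$, then $\sigma(\{\beta\})=0$ for every irrational $\beta$.
\end{lem}

\begin{proof}
Fix positive integers $k$ and $Q$. Let $\rho(n)=\phi(Q)$ if $n\equiv1\pmod Q$, and $\rho(n)=0$ otherwise. Put
$$\chi_Q(x)=\lim_j\E_j[\rho(p)e(px)].$$
By Lemma \ref{primes}, we have $|\chi_Q|\le1$, $\chi_Q(x)=0$ for irrational $x$, and $\chi_Q(x)=e(x)$ when $Qx=0$ in $\R/\Z$.

Take $g(p)=\rho(p)e(-pk\beta)$. Then
$$(R_g\widehat\sigma)_n=\int_{X_n}\chi_Q(n\theta-k\beta)\,d\sigma(\theta),\qquad X_n=\{\theta:n\theta-k\beta\in\Q/\Z\}.$$
The sets $X_n$ are pairwise disjoint. Indeed, a point in two of them would be rational, and then so would $\beta$. Thus $\sum_n|(R_g\widehat\sigma)_n|\le\|\sigma\|$. The operator $R_g$ annihilates every sequence tending to zero, so $R_g^2\widehat\sigma=0$. By Corollary \ref{rigid}(1), $R_g\widehat\sigma=0$.

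Since $X_k=\beta+\Q/\Z$, the $k$-th coordinate of this identity reads
$$\sum_{x\in\Q/\Z}\chi_Q(kx)\,\sigma(\{\beta+x\})=0 .$$
Letting $Q\to\infty$ through the factorials, we get $\sum_xe(kx)\sigma(\{\beta+x\})=0$ for every $k\ge1$. Now average over $1\le k\le N$ and let $N\to\infty$. Only the term $x=0$ survives, so $\sigma(\{\beta\})=0$.
\end{proof}

Next we treat rational atoms. Let $\psi$ be a primitive character of conductor $q$. Define a measure $\sigma_\psi$, carried by the reduced fractions $b/l$ with $q\mid l$, by
\begin{equation}\label{component}
\sigma_\psi(\{b/l\})=\frac{\overline{\psi(b)}}{\phi(l)}\sum_{a\in(\Z/l\Z)^\times}\psi(a)\,\sigma(\{a/l\}).
\end{equation}
Clearly $\|\sigma_\psi\|\le\|\sigma\|$ and $(\sigma_\psi)_\psi=\sigma_\psi$.

\begin{lem}\label{rational}
For every $\sigma$ we have $R_{\overline\psi}\,\widehat\sigma=\widehat{\sigma_\psi}$. Consequently, if $\widehat\sigma\in\cZ$ and $\sigma_\psi\ne0$, then $\widehat\sigma=\widehat{\sigma_\psi}$.
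\end{lem}

\begin{proof}
We compute $\lim_j\E_j[\overline{\psi(p)}e(pn\theta)]$ by Lemma \ref{primes}. For irrational $\theta$ it is zero. Let $\theta=a/l$ be reduced.

If $q\nmid l$, use the period $ql$. Since $q$ is the conductor of $\psi$, there is a unit $v_0$ modulo $ql$ with $v_0\equiv1\pmod l$ and $\psi(v_0)\ne1$. The substitution $v\mapsto v_0v$ shows that the limit is zero.

If $q\mid l$, use the period $l$ and substitute $b=av$. The limit is
$$\frac{\psi(a)}{\phi(l)}\sum_{b\in(\Z/l\Z)^\times}\overline{\psi(b)}\,e(nb/l).$$

Integrating with respect to $\sigma$ gives the first assertion. It follows that $R_{\overline\psi}^2\,\widehat\sigma=R_{\overline\psi}\,\widehat\sigma$. If $\sigma_\psi\ne0$, then $\widehat{\sigma_\psi}\ne0$ by \eqref{atoms}, and Corollary \ref{rigid}(2) gives the second assertion.
\end{proof}

\begin{rem}\label{sectors}
The measures $\sigma_\psi$ play the role of the classes in the decomposition of \cite[Theorem 1.3]{DG1}. The sequence $\psi$ is a joint eigenvector of the operators $p^{-1/2}T_p$, with eigenvalue $(\psi(p)p^{-1/2})_p\in\D^\infty$. Distinct primitive characters satisfy
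$$\sum_p\frac{|\psi(p)-\psi'(p)|^2}p=\infty,$$
so their eigenvalues are inequivalent in the sense of \cite{DG1}. For this reason an operator built from the tail alone can separate them, while the head variables in \eqref{headtail} stay free. Lemma \ref{rational} says that a zero-free function with a nonzero component in one class lies entirely in that class.
\end{rem}

\subsection{The description of the generators}\mbox{}

\medskip
\noindent\textbf{Proof of Theorem \ref{jumps}.}
Write $\nu=\nu_f$. Since $f$ is odd, $\nu$ is even.

\medskip
\noindent\textit{Step I. Every generator satisfies (1) and (2).}
\medskip

Let $f$ be a generator. By \eqref{parts} and Lemma \ref{hurwitz}, $\widehat\nu\in\cZ$. By assumption $\nu$ has an atom, and by Lemma \ref{irrational} this atom is a rational point, say with denominator $l$. So the function $a\mapsto\nu(\{a/l\})$ on $(\Z/l\Z)^\times$ is nonzero, and it has a nonzero Fourier coefficient on this group. Passing to the primitive character which induces the corresponding character modulo $l$, we find $\psi$ with $\nu_\psi\ne0$.

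By Lemma \ref{rational}, $\widehat\nu=\widehat{\nu_\psi}$. By \eqref{atoms}, $\nu_\psi$ is the discrete part of $\nu$, and (2) follows from \eqref{component}. The continuous part $\nu-\nu_\psi$ is even, and its Fourier coefficients of positive index vanish. Hence it is a multiple of Lebesgue measure, which proves (1).

\medskip
\noindent\textit{Step II. Under (1) and (2), $f$ is a generator if and only if (3) holds.}
\medskip

Conditions (1) and (2) give $\sum_k\phi(qk)|J_f(1/(qk))|\le\|\nu\|$ and
$$\widehat\nu_n=\sum_{k\ge1}J_f\Big(\frac1{qk}\Big)\gamma_k(n),\qquad\gamma_k(n)=\sum_{b\in(\Z/qk\Z)^\times}\overline{\psi(b)}\,e\Big(\frac{nb}{qk}\Big).$$
The integer $k$ has at most $2\phi(k)\le2\phi(qk)$ squarefree divisors, so the series $P_f$ converges absolutely.

Since $\psi$ is primitive, $\sum_{b\bmod q}\overline{\psi(b)}e(nb/q)=\tau\psi(n)$ for all $n$, where $\tau\ne0$ is the Gauss sum of $\overline\psi$ \cite[Chapter 3]{IK}. Removing the condition $(b,k)=1$ by M\"obius inversion, we obtain the standard formula
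\begin{align*}
\gamma_k(n)&=\sum_{d\mid k}\mu(k/d)\overline{\psi(k/d)}\sum_{b\bmod qd}\overline{\psi(b)}\,e\Big(\frac{nb}{qd}\Big)\\
&=\tau\sum_{d\mid k,\ d\mid n}\mu(k/d)\overline{\psi(k/d)}\,d\,\psi(n/d).
\end{align*}
Multiply by $J_f(1/(qk))\lambda^{[n]}/n$ and sum over $k$ and $n$. By \eqref{parts},
$$\sqrt2\,\pi\,Bf(\lambda)=\tau P_f(\lambda)\prod_p\Big(1-\frac{\psi(p)\lambda_p}p\Big)^{-1},\qquad\lambda\in\D_0^\infty .$$
Thus $Bf$ and $P_f$ have the same zeros in $\D_0^\infty$. Lemma \ref{hurwitz}(2) and Corollary \ref{modulus}(1) complete the proof. \qed

\medskip
\noindent\textbf{Proof of Corollary \ref{kozlov}.}
(1) For $f=\mathbf 1_{(0,r)}$ we have $\nu_f=2\delta_0-\delta_{r/2}-\delta_{-r/2}$. The atom at $0$ has denominator $1$, so the only possible character in Theorem \ref{jumps} is $\psi=1$. Conditions (1) and (2) of that theorem then say that $r/2$ is rational, with denominator $l\ge2$, and that $\pm r/2$ are the only reduced fractions with this denominator. Hence $\phi(l)\le2$, which means that $l\in\{2,3,4,6\}$ and $r=2/l$. The corresponding polynomials are
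$$\begin{array}{c|c}
r&P_f\\ \hline
1&4-2\zeta_2\\
2/3&3-\zeta_3\\
1/2&(2-\zeta_2)(1+\zeta_2)\\
1/3&2-(1-\zeta_2)(1-\zeta_3)
\end{array}$$
The first three have no zeros in $\D_0^\infty$. The last vanishes at $\zeta_2=\zeta_3=1-\sqrt2$.

(2) The only possible jumps are $J_f(0)=2f(0)$ and $J_f(\frac12)=-2f(1)$. There is no primitive character of conductor $2$, so again $\psi=1$. Condition (2) of Theorem \ref{jumps} holds automatically, and condition (1) says that $f$ is affine. Finally,
$$P_f(\zeta)=2\big(f(0)+f(1)\big)-2f(1)\zeta_2 .$$
This nonzero polynomial has no zeros with $|\zeta_2|<1$ exactly when $|f(0)+f(1)|\ge|f(1)|$. \qed

\begin{thebibliography}{NGN}

\bibitem[AN]{AN} E. Abakumov and N. Nikolski, \emph{Cyclic functions in polydiscs and balls via free polynomials and Fourier spectral smoothness}, arXiv:2612.00397.

\bibitem[Beu]{Beu} A. Beurling, \emph{On the completeness of $\{\psi(nt)\}$ on $L^2(0,1)$} (1945), in: The Collected Works of Arne Beurling, Vol. 2, Birkh\"auser, Boston, 1989, 378--380.

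\bibitem[Ca]{Ca} L. Carleson, \emph{Sets of uniqueness for functions regular in the unit circle}, Acta Math. \textbf{87} (1952), 325--345.

\bibitem[Cau]{Cau} J. G. Caughran, \emph{Factorization of analytic functions with $H^p$ derivative}, Duke Math. J. \textbf{36} (1969), 153--158.

\bibitem[DG1]{DG1} H. Dan and K. Guo, \emph{Dilation theory and analytic model theory for doubly commuting sequences of $C_{\cdot0}$-contractions}, arXiv preprint, July 2019.

\bibitem[DG2]{DG2} H. Dan and K. Guo, \emph{The periodic dilation completeness problem}, J. Lond. Math. Soc. (2) \textbf{103} (2021), 1--34.

\bibitem[DG3]{DG3} H. Dan and K. Guo, \emph{The Beurling--Wintner problem for characteristic functions}, arXiv preprint, 2020.

\bibitem[HLS]{HLS} H. Hedenmalm, P. Lindqvist and K. Seip, \emph{A Hilbert space of Dirichlet series and systems of dilated functions in $L^2(0,1)$}, Duke Math. J. \textbf{86} (1997), 1--37.

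\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., Providence, RI, 2004.

\bibitem[Kor]{Kor} B. I. Korenblum, \emph{Quasianalytic classes of functions in a circle}, Dokl. Akad. Nauk SSSR \textbf{164} (1965), 36--39.

\bibitem[Ko]{Ko} V. Ya. Kozlov, \emph{On the completeness of a system of functions of type $\{\varphi(nx)\}$ in the space $L^2$}, Dokl. Akad. Nauk SSSR \textbf{73} (1950), 441--444.

\bibitem[NGN]{NGN} J. H. Neuwirth, J. Ginsberg and D. J. Newman, \emph{Approximation by $\{f(kx)\}$}, J. Funct. Anal. \textbf{5} (1970), 194--203.

\bibitem[Ni1]{Ni1} N. Nikolski, \emph{In a shadow of the RH: cyclic vectors of Hardy spaces on the Hilbert multidisc}, Ann. Inst. Fourier \textbf{62} (2012), 1601--1626; addendum and corrigendum, ibid. \textbf{68} (2018).

\bibitem[Ni2]{Ni2} N. Nikolski, \emph{Dilated function systems: history, status report, and completeness via free polynomials}, arXiv:2612.00373.

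\bibitem[Nu]{Nu} A. E. Nussbaum, \emph{A note on quasi-analytic vectors}, Studia Math. \textbf{33} (1969), 305--309.

\bibitem[ST]{ST} J. A. Shohat and J. D. Tamarkin, \emph{The Problem of Moments}, Amer. Math. Soc., New York, 1943.

\bibitem[Win]{Win} A. Wintner, \emph{Diophantine approximations and Hilbert's space}, Amer. J. Math. \textbf{66} (1944), 564--578.

\end{thebibliography}

\end{document}
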